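\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{mvc}{The minimal volume conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\oo}{\mathfrak o}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Hyperbolic hybrids and a problem of Siegel]{Hyperbolic hybrids, arithmetic covolumes, and a problem of Siegel}
\author{Claude}
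\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $n\geq5$, the volume of an arithmetic hyperbolic orbifold with totally geodesic boundary is a whole multiple of the covolume of a maximal arithmetic lattice. The field of definition is assumed to have a unit of a certain signature, as $\Q$, $\Q(\sqrt2)$ and $\Q(\sqrt5)$ do. Over such fields it follows that no orbifold commensurable with a Gromov--Piatetski-Shapiro hybrid is smaller than the smallest arithmetic orbifold. The method also gives closed hyperbolic $n$-manifolds with finite first homology and arbitrarily large injectivity radius.
\end{abstract}

\maketitle

\section{Introduction}\label{s:1}

In 1988 Gromov and Piatetski-Shapiro cut two arithmetic hyperbolic manifolds along totally geodesic hypersurfaces, and glued a piece of one to a piece of the other \cite{GPS}. The resulting \emph{hybrids} were the first non-arithmetic examples in all dimensions. Later variations glue a piece to its mirror image \cite{Agol,BT,BHW}, use many pieces \cite{Rai,GL}, or use Coxeter polytopes \cite{Vin}.

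Siegel's problem asks for the least volume of a hyperbolic $n$-orbifold, or of a hyperbolic $n$-manifold. A piece is only part of the orbifold from which it was cut, so hybrids are natural competitors for the minimum. They are nevertheless expected to lose.

\begin{mvc}
In each dimension the least volume is attained by an arithmetic orbifold, in both the compact and the non-compact case. The same holds for manifolds.
\end{mvc}

We refer to \cite{BelICM} for the history. The conjecture holds for $n\leq3$, and for non-compact orbifolds with $n\leq9$ by work of Hild \cite{Hild}. For $n$ even the Gauss--Bonnet theorem gives
\[
\vol(M)=\kappa_n\chi(M),\qquad \kappa_n=(-2\pi)^{n/2}/(n-1)!!\,.
\]
The arithmetic manifolds with $|\chi|=1$ found by Ratcliffe and Tschantz for $n=4$ \cite{RT}, and by Everitt, Ratcliffe and Tschantz for $n=6$ \cite{ERT}, therefore have least volume. In higher dimensions the arithmetic minimum has been studied with Prasad's formula \cite{Bel04,BE}, and it eventually grows super-exponentially with $n$.

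That formula says nothing about the volume of a piece. Miyamoto \cite{Miy} bounded this volume below in terms of the area of the boundary, which compares it with an arithmetic orbifold of one dimension less. The work closest to ours is that of Emery \cite{Em17} and Emery and Mila \cite{EM}. They showed that the volume of a piece is a \emph{rational} multiple of an arithmetic covolume, and that the volume of a hybrid is a rational combination of such covolumes. Without control of the denominators this gives no lower bound.

This paper shows that there are no denominators. Say that the field of definition $k$ has a \emph{sign unit} if some unit of its ring of integers is negative at the real place that defines $H^n$, and positive at all other real places. The numbers $-1$, $1-\sqrt2$ and $(1-\sqrt5)/2$ are sign units of $\Q$, $\Q(\sqrt2)$ and $\Q(\sqrt5)$, and every totally real field of odd narrow class number has one. Non-compact hybrids are defined over $\Q$, so for them the condition is automatic. Our main result, Theorem \ref{t:main}, is the following.

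\begin{quote}
\emph{Let $n\geq5$, and let $k$ have a sign unit. If $N$ is an arithmetic piece over $k$, and $\Gamma$ is a maximal arithmetic lattice containing its fundamental group, then $\vol(N)/\covol(\Gamma)$ is a positive integer.}
\end{quote}

Hence no orbifold containing such a piece violates the minimal volume conjecture, whatever the rest of it looks like (Corollary \ref{c:contain}). For hybrids of the kind built by Gromov and Piatetski-Shapiro, the same is true of the entire commensurability class (Theorem \ref{t:class}).

The theorem also bears on the question, posed for $n=6$ in \cite[Problem 9.1]{ERT}, of which Euler characteristics occur. The Euler characteristic of a non-compact hybrid $12$-manifold is divisible by $691$, and that of a closed hybrid $6$-manifold over $\Q(\sqrt5)$ is divisible by $67$ (Theorem \ref{t:euler}).

We do not prove the minimal volume conjecture in general. Nor do we prove its manifold version for hybrids, since our comparison is with arithmetic orbifolds.

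The idea is to count the $\Gamma$-translates of the universal cover of $N$ that contain a given point. This number can only change across a rational hyperplane. We show that $\Gamma$ contains an element exchanging the two sides of any such hyperplane. All the jumps then cancel, and the count is constant. The same elements reverse the classes dual to totally geodesic hypersurfaces. Combined with a theorem of Bergeron, Millson and Moeglin, this yields closed manifolds with finite first homology in every dimension $n\geq5$ (Theorem \ref{t:b1}).

Lattices and pieces are described in \S\ref{s:2}, and hyperplanes are reversed in \S\ref{s:3}. The volume of a piece is computed in \S\ref{s:4}. The applications occupy \S\S\ref{s:5}--\ref{s:7}, and \S\ref{s:8} lists some open problems.

\section{Arithmetic lattices and their pieces}\label{s:2}

Throughout, $n\geq5$ and $k\subset\R$ is a totally real number field with ring of integers $\oo$. Let $(V,Q)$ be a quadratic space over $k$, of signature $(n,1)$ at the given real place and positive definite at the others. We take $H^n$ to be one sheet of the hyperboloid $Q=-1$ in $V\otimes_k\R$. A hyperplane of $H^n$ is \emph{rational} if it is orthogonal to a non-zero vector of $V$.

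Let $G$ be the algebraic group $O(V)/\{\pm1\}$. For a field $F\supset k$, the group $G(F)$ consists of the similitudes of $V\otimes F$ modulo scalars. In particular $G(\R)=\Isom H^n$, and $\delta\in O(V)$ acts on $H^n$ through whichever of $\pm\delta$ preserves the chosen sheet.

Fix an $\oo$-lattice $L\subset V$. The image of $O(L)$ in $G(\R)$ is a lattice, and it is cocompact exactly when $k\neq\Q$. Its commensurator is $G(k)$ \cite{Borel}. By an \emph{arithmetic lattice over $k$} we mean a group commensurable with such an image, up to conjugacy in $\Isom H^n$.

For each prime $\p$ of $k$, the group $G(k_\p)$ acts on the Bruhat--Tits building of $SO(V_\p)$. Point stabilizers are compact and open, and every compact subgroup fixes a point \cite[\S\S2--3]{Tits}. For almost all $\p$ the lattice $L_\p$ determines a point $o_\p$, with stabilizer $G(\oo_\p)$. If $b=(b_\p)$ is a family of points with $b_\p=o_\p$ for almost all $\p$, then
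\[
\Gamma_b=\{\gamma\in G(k):\gamma b_\p=b_\p\text{ for all }\p\}
\]
is an arithmetic lattice.

\begin{lemma}\label{l:bounded}
Let $\Delta$ be a subgroup of $G(k)$ with a finite index subgroup contained in the image of $O(L)$. Then $\Delta\subset\Gamma_b$ for some $b$. In particular, every maximal arithmetic lattice in $G(k)$ has the form $\Gamma_b$.
\end{lemma}

\begin{proof}
The closure of $\Delta$ in $G(k_\p)$ is compact, so it fixes a point $b_\p$. Finitely many coset representatives lie in $G(\oo_\p)$ for almost all $\p$, and for those $\p$ we may take $b_\p=o_\p$.
\end{proof}

Let $P\subset H^n$ be a closed convex set with non-empty interior, bounded by a locally finite family of disjoint hyperplanes. These are its \emph{walls}. Let $\Lambda$ be a discrete group of isometries preserving $P$. We call $N=P/\Lambda$ a \emph{piece} if $N$ has finite volume and $\partial P/\Lambda$ has finite area. The piece is \emph{arithmetic over $k$} if $\Lambda$ is contained in an arithmetic lattice over $k$. The group $\Lambda$ may have torsion, and may contain reflections.

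\begin{lemma}\label{l:rational}
Suppose that a subgroup of an arithmetic lattice in $G(k)$ preserves a hyperplane $H$ and acts on it with finite covolume. Then $H$ is rational. In particular, the walls of an arithmetic piece are rational.
\end{lemma}

\begin{proof}
Some subgroup of finite index acts through sheet-preserving elements of $O(L)$ that fix a normal vector to $H$. It is a lattice on $H$, so it fixes no non-zero vector in the linear span of $H$. Its fixed space in $V\otimes_k\R$ is therefore the normal line. This space is cut out by linear equations over $k$.
\end{proof}

\section{Reversing a hyperplane}\label{s:3}

An isometry \emph{reverses} a hyperplane if it preserves the hyperplane and exchanges its two sides. The reflection in a rational hyperplane does this, but it rarely belongs to a given lattice. We will use instead the negative of a rotation that fixes the normal vector and exchanges the two sheets of the hyperboloid. The argument is in the tradition of Eichler and Kneser: we solve the problem locally and then apply strong approximation.

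If a rotation $g$ is the product of the reflections in vectors $x_1,\dots,x_r$, its \emph{spinor norm} $\theta(g)$ is $Q(x_1)\cdots Q(x_r)$ modulo squares. For a quadratic space $W$, we write $O'(W)$ for the kernel of $\theta$ on $SO(W)$. The reflection in $x$ preserves $H^n$ exactly when $Q(x)>0$. Thus $g\in SO(V)$ exchanges the two sheets exactly when $\theta(g)<0$ at the given real place.

\begin{lemma}\label{l:local}
Let $b_\p$ be a point of the building at $\p$, let $v\in V_\p$, and let $u$ be a unit of $\oo_\p$. Then some $h\in SO(V_\p)$ fixes both $b_\p$ and $v$, and has $\theta(h)=u$.
\end{lemma}

\begin{proof}
The point $b_\p$ lies in an apartment. This apartment corresponds to a Witt decomposition
\[
V_\p=U_1\perp\cdots\perp U_w\perp V_0,
\]
with each $U_i$ a hyperbolic plane and $V_0$ anisotropic. The compact subgroups of $SO(U_1)\times\cdots\times SO(U_w)\times SO(V_0)$ fix the apartment pointwise. Since $\dim V_0\leq4$ and $\dim V\geq6$, either $w\geq2$, or $w=1$ and $\dim V_0=4$.

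Suppose that $w=1$. Then $V_0$ has a subspace of dimension $3$ orthogonal to $v$. Its rotation group is compact, and realizes every spinor norm \cite[91:6]{OM}. This provides $h$.

Now suppose that $w\geq2$. Identify $U_1\perp U_2$ with the space of $2\times2$ matrices under the determinant form, so that $U_1$ consists of the diagonal matrices and $U_2$ of the antidiagonal ones. Left and right multiplication by elementary matrices give two pairs of opposite root subgroups of $SO(V_\p)$. Each root element fixes a half-apartment determined by the valuation of its entry \cite[\S\S1.4, 2.1]{Tits}. It follows that there is an integer $m$ such that both row operations
\[
R_1\mapsto R_1+tR_2\quad(t\in\p^m),\qquad R_2\mapsto R_2+tR_1\quad(t\in\p^{1-m})
\]
fix $b_\p$. The same holds for column operations, with an integer $m'$ in place of $m$.

Let $(x_{ij})$ be the component of $v$ in $U_1\perp U_2$. If it is non-zero, choose an entry that minimizes
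\[
\ord x_{ij}+(i-1)(m-\tfrac12)+(j-1)(m'-\tfrac12).
\]
By minimality, one of the row operations above clears the other entry in its column, and one of the column operations then clears the other entry in its row. The resulting matrix is diagonal or antidiagonal.

So in all cases there is a rotation $\rho$ fixing $b_\p$ such that $\rho v$ is orthogonal to $U_i$, for $i=1$ or $i=2$. Let $\tau$ act on $U_i$ with eigenvalues $u$ and $u^{-1}$, and trivially on $U_i^\perp$. Then $\tau$ fixes $b_\p$ and $\rho v$, and $\theta(\tau)=u$. Take $h=\rho^{-1}\tau\rho$.
\end{proof}

For use in \S\ref{s:7}, we allow arbitrary level at the primes where the sign unit is a square.

\begin{proposition}\label{p:reverse}
Let $\varepsilon$ be a sign unit of $k$. For each $\p$ let $K_\p\subset G(k_\p)$ be a compact open subgroup, equal to $G(\oo_\p)$ for almost all $\p$. Assume that for every $\p$, either $K_\p$ is the stabilizer of a point of the building, or $\varepsilon$ is a square in $k_\p$. Then every rational hyperplane is reversed by an element of $G(k)\cap\prod_\p K_\p$.

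In particular, a maximal arithmetic lattice in $G(k)$ reverses every rational hyperplane.
\end{proposition}

\begin{proof}
Let $v\in V$ be normal to the hyperplane, and put $W=v^\perp$. We regard $SO(W)$ as the stabilizer of $v$ in $SO(V)$. The space $W$ has dimension $n\geq5$. It is indefinite at the given real place and positive definite at the others. By the Hasse--Minkowski theorem it represents both $1$ and $\varepsilon$. The product of the two corresponding reflections is an element $g\in SO(W)$ with $\theta(g)=\varepsilon$.

Let $T$ be a finite set of primes outside which $K_\p=G(\oo_\p)$, the element $g$ preserves $L_\p$, and $L_\p=\oo_\p v\perp(L\cap W)_\p$. For $\p\in T$, choose $h_\p\in SO(W_\p)$ with $\theta(h_\p)=\varepsilon$ and with image in $K_\p$. If $K_\p$ is a point stabilizer, Lemma \ref{l:local} supplies $h_\p$. Otherwise $h_\p=1$ will do. In both cases $g^{-1}h_\p\in O'(W_\p)$.

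We now apply the strong approximation theorem for indefinite spaces of dimension at least $3$ \cite[104:4]{OM}. It gives $\sigma\in O'(W)$ that preserves $(L\cap W)_\p$ for all $\p\notin T$, and is as close as we wish to $g^{-1}h_\p$ for all $\p\in T$. Since each $K_\p$ is open, we can arrange that $\delta=g\sigma$ has image in $K_\p$ for every $\p$.

As $\theta(\delta)=\varepsilon<0$, the rotation $\delta$ exchanges the two sheets. It therefore acts on $H^n$ as $-\delta$, and $-\delta v=-v$. This proves the first assertion. The second follows from Lemma \ref{l:bounded}.
\end{proof}

\section{The volume of a piece}\label{s:4}

\begin{theorem}\label{t:main}
Let $n\geq5$, and suppose that $k$ has a sign unit. Let $N=P/\Lambda$ be an arithmetic piece, and let $\Gamma\subset G(k)$ be a maximal arithmetic lattice containing $\Lambda$. Then there is a positive integer $m$ such that almost every point of $H^n$ lies in $\gamma^{-1}P$ for exactly $m$ cosets $\Lambda\gamma\in\Lambda\backslash\Gamma$. Consequently
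\[
\vol(N)=m\cdot\covol(\Gamma).
\]
\end{theorem}

\begin{proof}
Let $\phi(x)$ be the number of cosets $\Lambda\gamma$ with $\gamma x\in P$. The function $\phi$ is $\Gamma$-invariant, and unfolding gives
\begin{equation}\label{e:unfold}
\int_{H^n/\Gamma}\phi=\vol(N).
\end{equation}
In particular $\phi$ is locally integrable. We show that its distributional gradient vanishes.

Let $X$ be a smooth vector field on $H^n$ with compact support. For a unit spacelike vector $v$, let $F(v)$ be the flux of $X$ through the hyperplane orthogonal to $v$, in the direction of $v$. Then $F(-v)=-F(v)$.

Choose representatives $H_i$ for the $\Lambda$-orbits of walls of $P$. Let $v_i$ be the outward unit normal to $H_i$, and let $\Lambda_i$ be the stabilizer of $H_i$ in $\Lambda$. Since $\Lambda_i$ preserves $P$, it fixes $v_i$. The pairs consisting of a coset $\Lambda\gamma$ and a wall of $\gamma^{-1}P$ correspond bijectively to the elements of $\bigsqcup_i\Lambda_i\backslash\Gamma$. Applying the divergence theorem to each $\gamma^{-1}P$, we obtain
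\begin{equation}\label{e:flux}
\int_{H^n}\phi\,\dv X=\sum_i\ \sum_{\Lambda_i\gamma\in\Lambda_i\backslash\Gamma}F(\gamma^{-1}v_i).
\end{equation}
The right side converges absolutely. Indeed, $C=\sup_x\sum_{\gamma\in\Gamma}|X(\gamma x)|$ is finite because $\Gamma$ acts properly, and unfolding bounds the sum of the absolute values by $C$ times the area of $\partial P/\Lambda$.

Let $\Gamma_i$ be the stabilizer of $v_i$ in $\Gamma$. It acts discretely on $H_i$ and contains the lattice $\Lambda_i$, so $[\Gamma_i:\Lambda_i]$ is finite. The inner sum in \eqref{e:flux} is therefore
\[
[\Gamma_i:\Lambda_i]\sum_{v\in\Gamma v_i}F(v).
\]
By Lemma \ref{l:rational} and Proposition \ref{p:reverse}, the orbit $\Gamma v_i$ contains $-v_i$. It is thus invariant under $v\mapsto-v$, and the sum is zero.

Hence $\phi$ is almost everywhere equal to a constant $m$. This constant is an integer, and it is positive because $P$ has non-empty interior. The volume formula follows from \eqref{e:unfold}.
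\end{proof}

\begin{remark}
Some restriction on the dimension is necessary. Every closed orientable arithmetic surface contains a pair of pants with geodesic boundary, of area $2\pi$. On the other hand, the least covolume in a commensurability class of arithmetic Fuchsian groups over $\Q$ can be arbitrarily large.
\end{remark}

\section{The Siegel problem for hybrids}\label{s:5}

An orbifold \emph{contains} a piece if the interior of the piece embeds in it isometrically. The following is immediate from Theorem \ref{t:main}.

\begin{corollary}\label{c:contain}
Let $n\geq5$, and let $k$ have a sign unit. A hyperbolic $n$-orbifold that contains an arithmetic piece over $k$ has volume at least that of some arithmetic $n$-orbifold over $k$. The latter is compact if $k\neq\Q$ and non-compact if $k=\Q$.
\end{corollary}

A \emph{tiling} for a lattice $\Delta\subset\Isom H^n$ is given by a non-empty, locally finite family of disjoint hyperplanes. We require the family to be a finite union of $\Delta$-orbits, and the stabilizer of each hyperplane to act on it with finite covolume. The hyperplanes are the \emph{walls}, and the closures of the complementary regions are the \emph{tiles}. If $\Delta_P$ is the stabilizer of a tile $P$, then $P/\Delta_P$ is a piece.

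We call $\Delta$ a \emph{hybrid over $k$} if it has a tiling for which every $\Delta_P$ lies in an arithmetic lattice $A_P$ over $k$. The quadratic space may vary from tile to tile. Summing Theorem \ref{t:main} over the orbits of tiles gives, when $k$ has a sign unit,
\begin{equation}\label{e:sum}
\covol(\Delta)=\sum_i m_i\covol(\Gamma_i),
\end{equation}
where the $m_i$ are positive integers and the $\Gamma_i$ are maximal arithmetic lattices over $k$.

The lattices that matter most for Siegel's problem are the maximal ones, and a lattice containing a hybrid need not preserve its tiling. Call a hybrid \emph{mixed} if $A_P$ and $A_{P'}$ are incommensurable whenever the tiles $P$ and $P'$ share a wall. The examples of \cite{GPS} and \cite{GL} are mixed. We show that the tiling of a mixed hybrid is a commensurability invariant, adapting the Zariski density arguments of \cite{GPS,Rai,GL}. Here \emph{Zariski dense} means that the Zariski closure contains the identity component of $\Isom H^n$.

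\begin{lemma}\label{l:dense}
Let $P$ and $P'$ be tiles of two tilings, possibly equal, for the same lattice $\Delta$. If their interiors meet, then $\Lambda=\Delta_P\cap\Delta_{P'}$ is Zariski dense.
\end{lemma}

\begin{proof}
Let $Z$ be the Zariski closure of $\Lambda$. For a totally geodesic subspace $S$, let $G_S$ be the identity component of the group of isometries that preserve $S$ and fix all its normal vectors. We use three facts.
\begin{itemize}
\item[(i)] If a subgroup of $\Lambda$ preserves $S$, fixes its normal vectors and acts on $S$ with finite covolume, and $\dim S\geq2$, then $G_S\subset Z$. This is Borel's density theorem.
\item[(ii)] If $S_1\neq S_2$ are hyperplanes of a subspace $E$ with $\dim E\geq4$, then $G_{S_1}$ and $G_{S_2}$ generate $G_E$. This is because the Lie algebra of $G_{S_1}$ is maximal in that of $G_E$.
\item[(iii)] The quotient of a half-space by a discrete group has infinite volume.
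\end{itemize}

Suppose first that no wall of $P$ crosses a wall of $P'$. Then $C=P\cap P'$ is bounded by entire walls. The interior of $C/\Lambda$ embeds in $H^n/\Delta$, so by (iii) there are at least two of these walls. The side-preserving stabilizer in $\Delta$ of each one lies in $\Lambda$. The lemma follows from (i) and (ii).

Now suppose that a wall $H$ of $P$ crosses a wall $H'$ of $P'$. The set $H\cap P'$ is bounded in $H$ by the disjoint hyperplanes $S=H\cap H''$, where $H''$ runs over the walls of $P'$ that cross $H$. It has finite volume modulo its stabilizer, because $H$ does. By (iii) there are at least two such $S$.

Each $S$ also has finite volume modulo its stabilizer. To see this, note that the images of $H$ and $H''$ in $H^n/\Delta$ are closed, and that deep in a cusp they are cones over compact flat hypersurfaces. Their intersection is then a cone as well, of dimension $n-2\geq2$, and so has finite volume.

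A finite index subgroup of the stabilizer of $S$ preserves $H$, $H''$ and their sides. It therefore lies in $\Lambda$ and fixes the normal vectors of $S$. By (i) and (ii) we have $G_H\subset Z$. Symmetrically $G_{H'}\subset Z$, and (ii) completes the proof.
\end{proof}

\begin{theorem}\label{t:class}
Let $n\geq5$, and let $k$ have a sign unit. Every lattice commensurable with a mixed hybrid over $k$ is itself a hybrid over $k$. Its covolume has the form \eqref{e:sum}, and so is at least the least covolume of an arithmetic lattice over $k$.

If two of the lattices $A_P$ are incommensurable even up to conjugacy, then its covolume is at least twice that minimum.
\end{theorem}

\begin{proof}
We use the criterion that two arithmetic lattices with Zariski dense intersection are commensurable \cite[1.6]{GPS}.

Let $\Delta$ be a mixed hybrid with tiling $\mathcal T$. Let $\Delta'$ be commensurable with $\Delta$, and let $g\in\Delta'$. Both $\mathcal T$ and $g\mathcal T$ are tilings for the lattice $\Delta\cap g\Delta g^{-1}$. Attach to the tile $gP$ the arithmetic lattice $gA_Pg^{-1}$. By Lemma \ref{l:dense} and the criterion, tiles whose interiors meet have commensurable lattices attached to them.

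Suppose that some wall of $g\mathcal T$ is not a wall of $\mathcal T$. Then it meets the interior of a tile $P$ of $\mathcal T$. The two tiles of $g\mathcal T$ on either side of it both overlap $P$, so their lattices are commensurable. This contradicts the assumption that $\Delta$ is mixed. Applying the same argument to $g^{-1}$, we conclude that $\Delta'$ preserves $\mathcal T$.

The stabilizer $\Delta'_P$ of a tile contains $\Delta_P\cap\Delta'$ with finite index, and the latter group is Zariski dense by Lemma \ref{l:dense}. Hence $\lambda A_P\lambda^{-1}\cap A_P$ is Zariski dense for each $\lambda\in\Delta'_P$. By the criterion, $\lambda$ commensurates $A_P$. Thus $\Delta'_P$ lies in the group $G(k)$ belonging to $A_P$, and by Lemma \ref{l:bounded} it lies in an arithmetic lattice. This shows that $\Delta'$ is a hybrid, so \eqref{e:sum} applies.

Finally, if $\lambda\in\Delta'$ carries $P$ to $P'$, the same criterion shows that $\lambda A_P\lambda^{-1}$ is commensurable with $A_{P'}$. Under the last hypothesis there are therefore at least two $\Delta'$-orbits of tiles, and \eqref{e:sum} has at least two terms.
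\end{proof}

Passing to the orientation-preserving subgroup at most doubles a covolume. So in the last case, which includes the original examples of \cite{GPS}, there is even an \emph{orientable} arithmetic orbifold of no greater volume.

\section{The Euler characteristic of a hybrid}\label{s:6}

Let $n=2r$, and let $D(k,n)$ be the odd part of the numerator of the rational number
\[
Z(k,n)=\prod_{j=1}^r|\zeta_k(1-2j)|,
\]
where $\zeta_k$ is the Dedekind zeta function. Belolipetsky \cite{Bel04} and Emery \cite{Em14} used such numerators to restrict the Euler characteristics of arithmetic manifolds. The restriction survives cutting and pasting.

\begin{theorem}\label{t:euler}
Let $n\geq6$ be even, and let $k$ have a sign unit. Let $M$ be a hyperbolic $n$-manifold whose fundamental group is a hybrid over $k$, or is commensurable with a mixed hybrid over $k$. Then $D(k,n)$ divides $\chi(M)$.
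\end{theorem}

\begin{proof}
We recall two facts from \cite{Bel04,Em14}. First, by Prasad's formula, a principal arithmetic subgroup of $\mathrm{Spin}(V)$ has
\[
|\chi|=2^{1-r[k:\Q]}\,Z(k,n)\prod_\p\lambda_\p,
\]
where the local factors $\lambda_\p$ are positive integers, almost all equal to $1$. Second, a maximal orientation-preserving arithmetic lattice contains the image of a principal arithmetic subgroup with index a power of $2$.

It follows that every arithmetic lattice over $k$ has Euler characteristic in $\Z[\frac12]\cdot Z(k,n)$. By \eqref{e:sum}, Theorem \ref{t:class} and the Gauss--Bonnet theorem, the same is true of $\chi(M)$. As $\chi(M)$ is an integer, it is divisible by $D(k,n)$.
\end{proof}

For $k=\Q$ we have $D(\Q,12)=D(\Q,14)=691$ and $D(\Q,16)=691\cdot3617$. In these dimensions, then, hybrids cannot attain the Gauss--Bonnet bound over $\Q$.

For $k=\Q(\sqrt5)$ the values of $\zeta_k$ at $-1,-3,-5$ are $1/30$, $1/60$ and $67/630$. Hence $D(k,6)=67$. A closed orientable $6$-manifold has even Euler characteristic, so a closed orientable hybrid $6$-manifold over this field has volume at least $134\cdot8\pi^3/15$. The only general bound recorded in \cite{ERT} for closed orientable $6$-manifolds is $2\cdot8\pi^3/15$.

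\section{Closed manifolds with finite first homology}\label{s:7}

The nine non-compact manifolds of \cite{ERT} all have finite first homology. By contrast, Millson \cite{Mil} used totally geodesic hypersurfaces to produce congruence manifolds with positive first Betti number.

Closed manifolds with finite first homology and arbitrarily large injectivity radius are known for $n=3$ \cite{CD,BoE}, and for $n=7$, where they come from triality \cite{BC}. We know of no earlier construction in all dimensions. Ours depends on the following theorem of Bergeron, Millson and Moeglin \cite{BMM}, whose proof uses Arthur's endoscopic classification:

\begin{quote}
\emph{If $k\neq\Q$, $n\geq4$, and $M$ is the quotient of $H^n$ by a torsion-free congruence subgroup of $SO(V)$, then $H^1(M;\Q)$ is spanned by the classes dual to immersed closed totally geodesic hypersurfaces.}
\end{quote}

\begin{theorem}\label{t:b1}
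For every $n\geq5$ there are closed hyperbolic $n$-manifolds with finite first homology and arbitrarily large injectivity radius. They are orientable when $n$ is odd.
\end{theorem}

\begin{proof}
Take $k=\Q(\sqrt5)$, $\varepsilon=(1-\sqrt5)/2$ and $Q=x_1^2+\cdots+x_n^2+\varepsilon x_{n+1}^2$. Fix a lattice $\Gamma_b$, and a prime $\q$ at which $\varepsilon$ is a square. Choose a decreasing sequence of open normal subgroups $K^j$ of the stabilizer of $b_\q$, with trivial intersection. Put $\Gamma^j=\Gamma_b\cap K^j$.

The $\Gamma^j$ are normal in the cocompact lattice $\Gamma_b$, and have trivial intersection. For any $R$, only finitely many conjugacy classes of $\Gamma_b$ move some point a distance at most $R$. So for large $j$ the quotient $M_j=H^n/\Gamma^j$ is a closed manifold, and its injectivity radius tends to infinity.

For large $j$ the group $K^j$ also lies in the identity component of the algebraic group $G$. When $n$ is odd, the real points of that component preserve orientation, so $M_j$ is orientable.

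The group $\Gamma^j$ contains the image of a torsion-free congruence subgroup of $SO(V)$. Let $M'\to M_j$ be the corresponding finite cover. The transfer $H^1(M';\Q)\to H^1(M_j;\Q)$ is surjective. By the theorem quoted above and Lemma \ref{l:rational}, its source is spanned by the classes of co-oriented hypersurfaces coming from rational hyperplanes.

The transfer of such a class is a multiple of the class defined by the whole $\Gamma^j$-orbit of the co-oriented hyperplane. By Proposition \ref{p:reverse}, each hyperplane in this orbit occurs with both co-orientations, so the class is zero. Therefore $H^1(M_j;\Q)=0$.
\end{proof}

\section{Final remarks and open problems}\label{s:8}

Theorem \ref{t:main} shows that cutting along disjoint totally geodesic hypersurfaces cannot make an arithmetic lattice smaller. Each piece is spread evenly over the orbifold of a maximal lattice, and covers it a whole number of times. The sign unit was needed only to reverse hyperplanes, and the bound $n\geq5$ entered essentially only in Lemma \ref{l:local}.

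\begin{problem}
Decide whether Theorem \ref{t:main} holds for $n=4$, and for fields without a sign unit.
\end{problem}

The disjointness of the walls is more serious. Where two walls meet, our method reverses both at once, and the contribution of the corner does not cancel.

\begin{problem}
Find a piece with right-angled corners whose volume is not a whole multiple of the covolume of a maximal arithmetic lattice containing its group, or prove that none exists in high dimensions.
\end{problem}

Emery's rationality theorem \cite{Em17} applies to every lattice of $\Isom H^n$ contained in $G(k)$, whether or not it is a hybrid.

\begin{problem}
Decide whether such a lattice can be smaller than every arithmetic lattice in $G(k)$ when $n\geq5$.
\end{problem}

\begin{problem}
Construct a hyperbolic $12$-manifold of finite volume whose Euler characteristic is not divisible by $691$.
\end{problem}

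By Theorem \ref{t:euler}, a non-compact solution of the last problem cannot be a hybrid.

\end{document}
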